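# Positivity and local Hodge theory for Springer's orbit posets and twisted Bruhat orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Dyer proved that Springer's Kazhdan–Lusztig polynomials for $B\times B$-orbits exist for every Coxeter group, by embedding the orbit poset in a twisted Bruhat order. We lift their theorem from polynomials to sheaves. For every Coxeter group of finite rank, Springer's polynomials and their inverses are graded ranks of stalks which satisfy local hard Lefschetz and Hodge–Riemann relations. In particular they are nonnegative and monotone. We prove this for every spherical interval in every twisted Bruhat order.

## 1. Introduction

### Known results

Let $(W,S)$ be a Coxeter system of finite rank. Springer [S] defined a poset
$$V=\{[I,a,b]: I\subseteq S,\ a\in W^I,\ b\in W\}$$
with a dimension function $\dim$ and a directed graph. For a finite Weyl group, $V$ indexes the $B\times B$-orbits on the wonderful compactification. In that case Springer's polynomials $c_{w,v}$ compute local intersection cohomology, so they are nonnegative.

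For general $W$, Chen and Dyer [CD, Theorem 2.3] construct a Coxeter group $\hat W\supseteq W$, with reflections $\hat T$, and an isomorphism $\varphi$ from $V$ onto a convex subset of the twisted Bruhat order $(\hat W,\le_A)$, where $A=\hat T\setminus W$. It preserves differences of dimension, edges and $R$-polynomials. Consequently $c_{w,v}$ and the inverse polynomials $c^{\rm inv}_{w,v}$ exist. They are instances of Dyer's twisted Kazhdan–Lusztig polynomials [D1]. Writing the smaller argument first,
$$c_{w,v}=P_A(\varphi w,\varphi v),\qquad c^{\rm inv}_{w,v}=P_{\hat T\setminus A}(\varphi v,\varphi w).\tag{1}$$
Their theorem gives no information on the signs of the coefficients. Nonnegativity was observed experimentally by van der Kallen [K]; see also the conjectures in [CD, 2.8].

For ordinary Bruhat order, Elias and Williamson [EW] proved nonnegativity of the Kazhdan–Lusztig polynomials and their inverses. Plaza [P] and Baine [Ba] proved monotonicity, and Williamson [W] proved the local Hodge theory. When $W$ is **finite**, its longest element removes the twist [CD, 2.9], so nonnegativity and monotonicity for $V$ follow. This reduction is unavailable for infinite $W$.

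Geometric counterparts of $\varphi$ are the Bruhat atlases of He–Knutson–Lu and He–Xie (see [HX]), which concern finite Weyl groups. Twisted Schubert varieties (see [BH]) require a crystallographic group. Gobet [G] proves positivity for the *ordinary* Kazhdan–Lusztig basis expanded in twisted standard bases, which gives different polynomials from $P_A$. The recent work on combinatorial invariance and Chow rings [O, GGZZ] concerns ordinary Bruhat intervals.

### New results

**Theorem A.** Let $(W,S)$ be any Coxeter system of finite rank. Label the edges of $V$ by roots of $\hat W$ through $\varphi$, and let $w\le v$ in $V$.

1. The polynomial $c_{w,v}$ is the graded rank of the stalk at $w$ of the Braden–MacPherson sheaf with top $v$. Likewise, $c^{\rm inv}_{w,v}$ is the graded rank at $v$ of the sheaf with top $w$ on $V^{\rm op}$. These stalks carry canonical forms satisfying local hard Lefschetz and Hodge–Riemann relations.
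2. Both polynomials lie in $1+q\mathbb N[q]$. For $w\le z\le v$,
$$c_{w,v}-c_{z,v}\in\mathbb N[q],\qquad c^{\rm inv}_{w,v}-c^{\rm inv}_{w,z}\in\mathbb N[q].$$
3. We have $c_{w,v}=1$ if and only if each $z\in[w,v]$ has exactly $\dim v-\dim z$ outgoing edges in $[w,v]$.

**Theorem B.** The corresponding statements hold for $P_A(x,w)$ for every Coxeter system of finite rank, every initial section $A$ of a reflection order, and every spherical pair $(x,w)$.

Spherical pairs are those for which $P_A$ is defined in [CD, §3]. Theorem 5.1 gives the precise Hodge-theoretic statement. To my knowledge, even nonnegativity was open in the generality of either theorem. We do not treat the three-parameter polynomials of [CD, 2.8].

### Method and credit

The sheaves are those of Braden–MacPherson [BM], and the translation functors follow Fiebig [F]. Dyer [D2] developed related categories for twisted orders. The residue conditions of §4 are modelled on Kostant–Kumar localization. Alternating between hard Lefschetz and Hodge–Riemann goes back to McMullen and de Cataldo–Migliorini. Factoring a linear class and deforming a form along an edge are ideas from [EW, W].

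The proofs in [EW, W] ascend from the identity using reduced words and Rouquier complexes. A twisted order may have no minimal or maximal element. We therefore induct on the length of an interval, construct the factorization one vertex at a time, and make the comparison of signatures reversible. The proof does not use the theorems of [EW, W].

## 2. Twisted orders

From now on $(W,S)$ is any Coxeter system of finite rank, with reflections $T$, and $A\subseteq T$ is an initial section of a reflection order. The facts recalled here are from [D1], as summarized in [CD, §3].

Let $E$ have basis $\{\alpha_s\}_{s\in S}\cup\{\rho\}$ over $\mathbb R$. Choose a symmetric form with $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$ and $(\rho,\alpha_s)=1$. Then $W$ acts by reflections, with positive roots $\Phi^+$. Let $\Psi$ consist of the positive roots of the reflections outside $A$ and the negative roots of those in $A$.

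With $N(x)$ the left inversion set, put $\ell(x)=|N(x)|-2|N(x^{-1})\cap A|$. For $\beta\in\Psi$, one has $\ell(x)<\ell(xs_\beta)$ if and only if $x\beta\in\Phi^+$. In that case draw an edge $x\to xs_\beta$ with *label* $\beta$. These edges generate the order $\le\;=\;\le_A$.

The labels at a vertex are pairwise nonproportional. For $s\in S$ we have:

* If $x<sx$, then $\ell(sx)=\ell(x)+1$, and this edge has label $x^{-1}\alpha_s$.
* If $x\to y$ and $y\ne sx$, then $sx\to sy$ with the same label.
* (Z-property.) If $x<sx$ and $w<sw$, then $x\le w\iff x\le sw\iff sx\le sw$. In particular, $[x,sw]$ is stable under left multiplication by $s$.

A *linear class* is a function $\eta:W\to E$ whose values at the ends of each edge are congruent modulo its label. Examples are $y\mapsto y^{-1}v$ for $v\in E$. Put $\rho_y=y^{-1}\rho$, so that $\rho_y-\rho_{sy}=y^{-1}\alpha_s$.

The *spherical pairs* form the smallest set containing $(1,1)$ and closed under the following rule. If $x<sx$, $w<sw$, and one of $(x,w)$, $(sx,sw)$ is spherical, then both are, and so is $(x,sw)$. This is the condition $(x,w)\longrightarrow(1,1)$ of [CD]. The *length* of $(x,w)$ is $\ell(w)-\ell(x)$.

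Spherical intervals are finite, and their subintervals are spherical. Indeed, the rule preserves these properties. Write $\{y,sy\}=\{y_-<y_+\}$. If $y\le z$ in $[x,sw]$, then $y_-\le z_-$ in $[x,w]$ and $y_+\le z_+$ in $[sx,sw]$. The rule now covers every case except $(y,z)=(y_+,z_-)$, and such a pair lies in both intervals.

**Induction principle.** A property holds for all spherical pairs of length $d>0$ provided that, whenever $x<sx$ and $w<sw$:

* **(I)** it holds for $(x,sw)$ if this pair is spherical of length $d$;
* **(II)** it holds for $(x,w)$ if and only if it holds for $(sx,sw)$, if these pairs are spherical of length $d$.

To see this, consider the last step that increases length in a derivation of the pair from $(1,1)$.

We normalize $R_{x,z}(u^2)=(-u)^{\ell(z)-\ell(x)}R^A_{x,z}$, with $R_{x,z}=0$ if $x\not\le z$. Thus $R_{x,x}=1$. For $x<sx$ and $z<sz$ in an $s$-stable spherical interval,
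$$R_{sx,sz}=R_{x,z},\qquad R_{x,sz}=(q-1)R_{x,z}+qR_{sx,z}.\tag{2}$$
Write $\bar p(q)=p(q^{-1})$ and $P_{x,w}=P_A(x,w)$. Then $P_{w,w}=1$, and for a spherical pair of length $d>0$,
$$\deg P_{x,w}<d/2,\qquad q^d\bar P_{x,w}=\sum_{x\le z\le w}R_{x,z}P_{z,w}.\tag{3}$$

## 3. Sheaves

Let $\Lambda=\operatorname{Sym}E$, with $E$ in degree one, and let $\mathfrak m$ be its maximal graded ideal. We write $\operatorname{rk}$ for graded rank. The shift $\langle j\rangle$ raises degrees by $j$.

Let $I$ be an upper set in a spherical interval. A *sheaf* $M$ on $I$ consists of finitely generated graded free modules $M_y$, the *stalks*, and degree zero maps $r_{yz}:M_y\to M_z/\beta M_z$ for the edges $y\to z$ with label $\beta$. Morphisms are families of maps commuting with the $r_{yz}$. A *section* over a subset is a family $(a_y)$ with $r_{yz}a_y=a_z \bmod\beta$ on all its edges. Linear classes act on sections.

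Let $r_y=\bigoplus_z r_{yz}$. The *costalk* is $M_y^!=\ker r_y$. The product of the outgoing labels at $y$ kills $M_y/M_y^!$.

Let $M_{\partial y}\subseteq\bigoplus_{y\to z}M_z/\beta M_z$ be the image of the sections over $I_{>y}$. Call $M$ *pure* if $r_y(M_y)=M_{\partial y}$ for all $y$.

The Braden–MacPherson sheaf $B(w)$ has $B(w)_w=\Lambda$ and vanishes outside $I_{\le w}$. For $y<w$, its stalk is the minimal graded free cover of $B(w)_{\partial y}$. It is pure, lives in degrees $\ge0$, and satisfies
$$B(w)_y^!\subseteq\mathfrak mB(w)_y\qquad(y<w).\tag{4}$$
Its stalk and costalk at $y$ depend only on the labelled interval $[y,w]$.

**Lemma 3.1.** For pure sheaves, sections and homogeneous morphisms over upper sets extend to $I$. Global sections surject onto stalks, and each $r_{yz}$ is surjective. Every pure sheaf is a direct sum of sheaves $B(z)\langle j\rangle$.

*Proof.* Extend across a maximal missing vertex using purity and, for morphisms, freeness. An element of $M_y$ extends to $I_{\ge y}$ by purity, and hence to $I$. Extending an element of $M_z$ in this way shows that $r_{yz}$ is onto.

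At a maximal vertex $z$ of the support, split off a summand $\Lambda\langle j\rangle$ of $M_z$. Extend to morphisms $B(z)\langle j\rangle\to M\to B(z)\langle j\rangle$. The composite is invertible, by descending induction and minimality of the covers. Split off this summand and repeat. ∎

### Translation

Let $M$ be pure on an $s$-stable spherical interval $I$. Let $H_y=H_{sy}$ be its module of sections over $\{y,sy\}$. For $x<sx$, with label $\beta$, there is a split exact sequence
$$0\to M_{sx}\langle1\rangle\xrightarrow{(0,\beta)}H_x\to M_x\to0.\tag{5}$$
Global sections surject onto $H_x$. This holds because they surject onto both stalks and the linear class $y\mapsto\rho_x-\rho_y$ has values $(0,\beta)$ on $(x,sx)$.

Define $(\theta M)_y=H_y$. On the edge $x\to sx$, use reduction modulo $\beta$. On any other edge $y\to z$, with label $\gamma$, use $r_{yz}\oplus r_{sy,sz}$.

This last map lands in $H_z/\gamma H_z$. Indeed, $\gamma$ is a nonzerodivisor on $(M_z\oplus M_{sz})/H_z$, so $H_z/\gamma H_z$ embeds in $(M_z\oplus M_{sz})/\gamma$. Moreover, every element of $H_y$ extends to a global section.

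**Lemma 3.2.** The sheaf $\theta M$ is pure. For $x<sx$ we have $(\theta M)_x^!=\beta(\theta M)_{sx}^!$ and an exact sequence
$$0\to M_x^!\to(\theta M)_{sx}^!\to M_{sx}^!\to0.\tag{6}$$

*Proof.* Over an $s$-stable upper set, sections of $M$ are the same as *invariant* sections of $\theta M$, meaning those with $h_y=h_{sy}$. So global sections surject onto the stalks of $\theta M$.

For any section $h$ over such a set, put $h'_y=(h_y-h_{sy})/(y^{-1}\alpha_s)$. This is an invariant section, because along an edge $y\to z\neq sy$ the denominators are congruent and nonzero modulo the label. The section $(h_y-\rho_yh'_y)_y$ is also invariant. Hence $h$ extends to $I$.

It remains to extend sections from $I_{>y}$ to $y$, for $y=x$ and $y=sx$ with $x<sx$. The upper set $U=I_{\ge x}\setminus\{x,sx\}$ is $s$-stable. Given a section over $I_{>x}$, subtract a global section to make it vanish on $U$, and then copy its value at $sx$ to $x$. Given a section over $I_{>sx}$, note that every $y\in U\setminus I_{>sx}$ has $y<sy$, by the Z-property. The first case therefore extends the section to $U$, and from there it extends to $I$.

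The costalk $(\theta M)^!_{sx}$ consists of the sections of $M$ over $I_{\ge x}$ supported on $\{x,sx\}$. So Lemma 3.1 gives (6). Finally, $(\theta M)_x^!=\beta H_x\cap(\theta M)_{sx}^!=\beta(\theta M)_{sx}^!$, since the labels are nonproportional. ∎

If $w<sw$, then $\theta B(w)$ on $[x,sw]$ is the sum of one copy of $B(sw)$ and shifts of sheaves $B(z)$ with $z<sw$.

**Lemma 3.3.** If $M$ is pure, then $M_x^!$ is free of graded rank $\pi_x(M):=\sum_zR_{x,z}\operatorname{rk}M_z$.

*Proof.* Call $M$ *good at $x$* if this holds. If two of $M$, $M'$, $M\oplus M'$ are good at $x$, so is the third. It therefore suffices to treat $B(w)$. We induct on the length of $(x,w)$, length zero being clear.

For $x<sx$, equations (2) and (5) give
$$\pi_{sx}(\theta M)=\pi_x(M)+\pi_{sx}(M),\qquad \pi_x(\theta M)=q\,\pi_{sx}(\theta M).$$
Take $M=B(w)$ with $w<sw$. In case (I), $M$ is good at $x$ and $sx$. By Lemma 3.2, $\theta M$ is good at $x$, and hence so is $B(sw)$.

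In case (II), $M$ and all $B(z)$ with $z<sw$ are good at $sx$. By (6), $M$ is good at $x$ if and only if $\theta M$ is good at $sx$. This holds if and only if $B(sw)$ is good at $sx$. ∎

## 4. Pairings

Let $\Lambda'$ be $\Lambda$ with all roots inverted. Put $\chi_y(\beta)=1$ if $y\beta<0$, and $\chi_y(\beta)=0$ otherwise. The finite product
$$e_y=\prod_{\beta\in\Psi}\beta^{\chi_y(\beta)-\chi_1(\beta)}$$
has degree $\ell(y)$. For an edge $y\to z$ with label $\beta$, the function $\beta e_y/e_z$ has neither a zero nor a pole along $\beta$. It equals $1$ if $z=sy$.

Let $\omega(I)$ be the graded module of families $(g_y)_{y\in I}$ in $\Lambda'$ satisfying the following *conditions at $y$*, for every $y\in I$ and $\beta\in\Psi$:

* if $\beta$ labels an edge $y\to z$ in $I$, then $e_y(g_y-g_z)$ is regular along $\beta$;
* otherwise $e_yg_y$ is regular along $\beta$.

Extension by zero from a lower subset preserves these conditions.

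For $s$-stable $I$, put $a_y=y^{-1}\alpha_s$ and $(\partial g)_y=(\partial g)_{sy}=(g_y-g_{sy})/a_y$. We claim:

$(*)$ *Suppose $x<sx$ and $g$ satisfies the conditions at all vertices $>x$. Then $g$ satisfies them at $x$ if and only if $\partial g$ satisfies them at $sx$. In that case $\partial g$ also satisfies them at $x$.*

The identity $e_{sx}(\partial g)_{sx}=e_x(g_x-g_{sx})$ handles every root except the labels $\gamma$ of edges $x\to z\ne sx$. For these, use
$$(\partial g)_x-(\partial g)_z=\frac{(g_x-g_z)-(g_{sx}-g_{sz})}{a_x}+(g_z-g_{sz})\Big(\frac1{a_x}-\frac1{a_z}\Big).$$
After multiplication by $e_x$, the last term is regular along $\gamma$: its first factor has at most a simple pole, and its second factor vanishes. This proves $(*)$.

**Lemma 4.1.** For spherical $(x,w)$, restriction $\omega([x,w])\to\omega((x,w])$ is onto.

*Proof.* Induct on length. Given the shorter cases, the assertion is equivalent to the existence of $g^w\in\omega([x,w])$ with $e_wg^w_w=1$. In one direction, extend from $w$ one vertex at a time. In the other, $e_zg_z\in\Lambda$ at a maximal vertex $z$ of the support of $g$, so we can subtract a multiple of $g^z$ and repeat.

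Let $x<sx$ and $w<sw$. Then $\partial g^w$ serves as $g^{sw}$. This proves (I) and the forward direction of (II). Conversely, extend $g\in\omega((x,w])$ by zero to $(x,sw]$. Extend $\partial g$ from $(sx,sw]$ to $sx$, and choose $g_x$ to produce this value. Now apply $(*)$. ∎

A *pairing of weight $n$* between pure sheaves $M,N$ is a family of $\Lambda$-bilinear maps $b_y:M_y\times N_y\to\Lambda'$ of degree $\ell(y)-n$, such that $(b_y(a_y,c_y)/e_y)_y\in\omega(I)$ for all global sections $a,c$.

By Lemma 3.1, this condition is local. It says that $b_y$ has at most simple poles, only along outgoing labels, and that on each edge
$$\beta\,b_y(a,c)\equiv(\beta e_y/e_z)\,b_z(r_{yz}a,r_{yz}c)\pmod\beta.\tag{7}$$
The congruence is read in the fraction field of $\Lambda/\beta$.

A symmetric pairing on $M$ is *perfect* if it identifies $M_y^!$ with the dual $M_y^*$ for every $y$. In that case $b_z$ is nondegenerate modulo each incoming label $\beta$, because $M_z^!$ and $M_z$ agree after localizing at the prime $(\beta)$.

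We use four properties.

**(P1)** The value of $b_y$ lies in $\Lambda$ if one argument is in the costalk, or if $b_z=0$ for all $z>y$. This follows from (7).

**(P2)** A symmetric pairing extends from $(x,w]$ to $[x,w]$. To see this, extend a homogeneous basis of $M_x$ to sections, and apply Lemma 4.1 to each unordered pair of them.

**(P3)** Suppose $M$ has a perfect pairing of weight $n$, and $C$ has a symmetric pairing of weight $n-1$. Then a degree zero morphism $f:M\to C$ has an adjoint morphism $f^*:C\to M$ of degree one.

Indeed, by (P1) and perfectness, the equation $b_y(a,f^*c)=b^C_y(fa,c)$ for $a\in M_y^!$ defines $f^*c\in M_y$. The equation then holds for all $a\in M_y$. Compatibility with edges follows from (7), surjectivity of $r_{yz}$, and nondegeneracy modulo $\beta$.

**(P4)** A symmetric pairing of weight $n$ on $M$ induces one of weight $n+1$ on $\theta M$. For $x<sx$ it is
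$$b^\theta_{sx}=b_x\oplus(-\beta^{-1}b_{sx}),\qquad b^\theta_x=\beta^{-1}b^\theta_{sx}.\tag{8}$$
It suffices to test this on invariant sections, where it follows from $(*)$.

## 5. The Hodge-theoretic statement

Let $X$ be a finite-dimensional real space with a symmetric form $b$ and an exhaustive filtration $0=F_{-1}\subseteq F_0\subseteq\cdots$. Vectors in $X_k=F_k\cap F_{k-1}^\perp$ are *primitive of degree $k$*. We call $X$:

* *Lefschetz* if $b$ is nondegenerate on every $F_k$;
* *weakly polarized* if $(-1)^kb$ is positive semidefinite on every $X_k$;
* *polarized* if it has both properties.

If $X$ is Lefschetz, then $F_k=X_0\oplus\dots\oplus X_k$ orthogonally. Its *defect* is $\sum\delta_kq^k$, where $\delta_k$ counts the negative squares of $(-1)^kb$ on $X_k$. Thus
$$\operatorname{signature}(b|F_k)=\sum_{i\le k}(-1)^i(\dim F_i/F_{i-1}-2\delta_i).\tag{9}$$
The defect is additive on orthogonal filtered sums and locally constant in continuous families of Lefschetz forms. It vanishes exactly when $X$ is polarized.

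A functional $\xi\in E^*$ defines an evaluation $\Lambda\to\mathbb R$. For a graded free module $L$, put $L_\xi=L\otimes_\Lambda\mathbb R$, and let $F_k$ be the image of the elements of degree $\le k$. The associated graded space is $L/\mathfrak mL$.

Call $\xi$ *admissible* for $(x,w)$ if it is positive on the labels of the edges leaving $x$ in $[x,w]$. A pairing $b_x$ can then be evaluated at $\xi$. The admissible functionals form a convex set. Any $\xi$ positive on $x^{-1}\Phi^+$ is admissible at $x$, and also at $sx$ if $x<sx$.

**Theorem 5.1.** Let $(x,w)$ be spherical of length $d$.

**(a)** $\operatorname{rk}B(w)_x=P_{x,w}$ and $\operatorname{rk}B(w)_x^!=q^d\bar P_{x,w}$.

**(b)** On $[x,w]$, the sheaf $B(w)$ has a unique pairing $b^w$ of weight $\ell(w)$ with $b^w_w(1,1)=1$. It is symmetric and perfect.

**(c)** $B(w)_{x,\xi}$ is polarized for every admissible $\xi$.

Part (c) is the filtered formulation of local hard Lefschetz and Hodge–Riemann; compare [W].

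## 6. Proof of Theorem 5.1

The case $d=0$ is clear. Let $d>0$, and assume the theorem for all shorter spherical pairs. Each step below is then also available for smaller lengths. Write $M=B(w)$ and $n=\ell(w)$.

A *standard sheaf of weight $m$* is a sheaf with pairing of the form
$$\bigoplus_z\big(B(z)\langle j_z\rangle\otimes K_z,\ b^z\otimes\kappa_z\big),\qquad \ell(z)+2j_z=m,$$
where $\kappa_z$ is a symmetric form on a real vector space $K_z$. It is *positive* if every $(-1)^{j_z}\kappa_z$ is positive definite. Wherever the theorem is known for its summands, a positive standard sheaf is perfect and has polarized stalks.

### Step 1. Duality

By uniqueness, the pairings on the intervals $[y,w]$ with $y>x$ glue. Extend them by (P2) to a symmetric pairing $b$ on $[x,w]$. We show that $b$ is perfect at $x$.

Put $p=\operatorname{rk}M_x$, $p^!=\operatorname{rk}M_x^!$ and $P=P_{x,w}$. Lemma 3.3, induction and (3) give
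$$p-p^!=P-q^d\bar P.\tag{10}$$
By (P1), the form $b_x$ induces a map
$$M_x/M_x^!\longrightarrow (M_x^!)^*/M_x^*.$$
This map is injective. Indeed, if $b_x(a,M_x)\subseteq\Lambda$, then (7) and nondegeneracy modulo the labels give $r_xa=0$.

After shifting degrees by $d$, the two Hilbert series have numerators $p-p^!$ and $q^d\,\overline{(p^!-p)}$. These agree by (10), so the map is bijective. Both free presentations are minimal by (4). Hence $M_x\to(M_x^!)^*$ and $M_x^!\to M_x^*$ are isomorphisms. In particular, $p^!=q^d\bar p$.

For admissible $\xi$ we have $(M_x^!)_\xi=M_{x,\xi}$. Let $G$ be the filtration coming from $M_x^!$. Dual bases give $F_k^\perp=G_{d-k-1}$, and (4) gives $G_j\subseteq F_{j-1}$. Therefore
$$F_k^\perp=G_{d-k-1}\subseteq F_{d-k-2}.\tag{11}$$

### Step 2. Factoring a linear class

Call a linear class $\eta$ *effective* if $\eta_w=0$ and, for each $y\in(x,w)$, some $\xi$ is positive on both $y^{-1}\Phi^+$ and $\eta_y$. We need two examples:
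$$\eta_y=\rho_y-\rho_w,\qquad\text{and, if }w<sw,\qquad \eta_y=\rho_{sy}-\rho_{sw}.\tag{12}$$
In the first, $y\eta_y=\rho-g\rho$ with $g=yw^{-1}\ne1$. In the second, $y\eta_y=\rho-g\rho-\alpha_s$ with $g=yw^{-1}s\notin\{1,s\}$. Now $\rho-g\rho$ is the sum of the positive roots made negative by $g^{-1}$. So in both cases $y\eta_y$ is a combination of simple roots with at least one positive coefficient. This gives the required $\xi$.

Fix a degree zero global section $\sigma$ of $M$ with $\sigma_w=1$.

**Claim.** For effective $\eta$, there are a positive standard sheaf $C$ of weight $n-1$, with summands indexed by $x<z<w$, and a degree zero morphism $f:M\to C$ on $[x,w]$, such that:

**(F1)** $b^C_y(fa,fc)=\eta_yb_y(a,c)$ for $y>x$, and also for $y=x$ when $\deg a+\deg c\le d-2$;

**(F2)** $M_x=\Lambda\sigma_x+f^*C_x+M_x^!$.

*Proof.* We construct $C$ and $f$ on increasing upper sets of $(x,w]$, starting with $C=0$ on $\{w\}$. Along with (F1), we arrange that $f^*C_y^!=M_y^!$ for $y\ne w$.

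Add a maximal missing vertex $y>x$, and put $m=n-\ell(y)<d$. Extend $C$ using its summands $B(z)$, and extend $f$ by Lemma 3.1. By (P1), the form
$$\kappa=\eta_yb_y-b^C_y(f\,\cdot,f\,\cdot)$$
is $\Lambda$-valued, of degree $1-m$.

Choose $\xi$ as in the definition of effectiveness. Both $M_{y,\xi}$ and $C_{y,\xi}$ are polarized by induction. We have:

$(\dagger)$ *If $a\ne0$ is primitive of degree $i$ and $fa\in F_{i-1}$, then $(-1)^i\kappa(a,a)>0$.*

Indeed, $f^*F_{i-2}\subseteq F_{i-1}$, so $fa$ is primitive of degree $i-1$. Hence $(-1)^ib^C_y(fa,fa)\le0$, whereas $(-1)^i\xi(\eta_y)b_y(a,a)>0$.

The module $M_y$ is generated in degrees $\le k:=(m-1)/2$. If $m$ is even, this forces $\kappa=0$.

If $m$ is odd, let $K$ be the degree $k$ part of $M_y/\mathfrak mM_y$. For degree reasons, $\kappa$ is pulled back from a real form on $K$, along the projection $M_y\to\Lambda\otimes K$ which kills the generators of lower degree. The stalk $C_y$ is generated in degrees $<k$. So $(\dagger)$ shows that $(-1)^k\kappa$ is positive definite on $K$. Add to $C$ the summand $B(y)\langle k\rangle$ with multiplicity space $(K,\kappa)$, and use the projection as the new component of $f$. On the current upper set this changes nothing except at $y$.

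In either case (F1) now holds at $y$. Apply $(\dagger)$ to the resulting $C$ and $f$, for which $\kappa=0$. It shows that $f_y$ is injective on associated graded spaces, that is, modulo $\mathfrak m$. Hence $f_y$ is split injective. By perfectness its transpose is $f^*:C_y^!\to M_y^!$, which is therefore onto.

Finally, extend $C$ and $f$ to $x$ without adding a summand. The error in (F1) at $x$ is $\Lambda$-valued of degree $1-d$, so it vanishes in the stated range.

For (F2), take a global section of $M$ and subtract a multiple of $\sigma$ to make it vanish at $w$. If $y>x$ is maximal in its support, its value at $y$ lies in $M_y^!=f^*C_y^!$. A preimage in $C_y^!$ extends to a global section of $C$ supported on $[x,y]$, by Lemma 3.1. Subtract the image of this section under $f^*$, and repeat. What remains is supported at $x$, and so lies in $M_x^!$. ∎

### Step 3. Hard Lefschetz and the ranks

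Apply Step 2 to the first class in (12), and let $\xi$ be admissible for $(x,w)$. Suppose $M_{x,\xi}$ is not Lefschetz. Choose $k$ minimal such that there is a nonzero $a\in F_k\cap F_k^\perp$. We show that $a\in F_{k-1}$, contradicting minimality.

If $2k\ge d-1$, this follows from (11). Suppose $2k\le d-2$. By adjunction, $fa$ is primitive of degree $k$, and by (F1) it is isotropic. Since $C_{x,\xi}$ is polarized, $fa=0$.

Thus $a$ is orthogonal to the image of $f^*$. It is also orthogonal to $\sigma_x\in F_0$ and to $G_{d-k-1}=F_k^\perp$. Taking homogeneous components in (F2) gives $a\perp F_{d-k-1}$. Now (11) gives $a\in F_{k-1}$.

So $M_{x,\xi}$ is Lefschetz. By convexity its defect does not depend on the admissible $\xi$. Denote it by $\delta(x,w)$.

For $k=\lfloor(d-1)/2\rfloor$, (11) gives $F_k^\perp\subseteq F_k$, so $F_k^\perp=0$. Hence $\deg p<d/2$. Since $p^!=q^d\bar p$, equation (10) forces $p=P$. This proves (a).

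Next consider a pairing of weight $m$ between $B(z)\langle j\rangle$ and $B(z')\langle j'\rangle$, on an interval of length $\le d$, where $\ell(z)+2j=\ell(z')+2j'=m$. If it vanishes above $y$, it is $\Lambda$-valued at $y$. By (a), it then vanishes at $y$ for degree reasons, unless $y=z=z'$. This proves the uniqueness in (b). It also proves:

**(U)** On an interval of length $\le d$, every symmetric pairing of weight $m$ on a sum of sheaves $B(z)\langle j\rangle$ with $\ell(z)+2j=m$ is standard.

It remains to prove that $\delta(x,w)=0$.

### Step 4. Decomposing a translate

Let $x<sx$ and $w<sw$, with $(x,w)$ spherical of length at most $d$. Put $N=\theta B(w)$ on $[x,sw]$, with the pairing (8).

For $y<sy$ in this interval, put $m=n-\ell(y)$. By (a) and (5),
$$h:=\operatorname{rk}N_y=\operatorname{rk}N_{sy}=P_{y,w}+qP_{sy,w},$$
where $P_{sy,w}=0$ if $sy\not\le w$. Since $sy\ne w$, we have $\deg h\le m/2$. Lemma 3.2 gives $\operatorname{rk}N_{sy}^!=q^m\bar h$ and $\operatorname{rk}N_y^!=q^{m+1}\bar h$. So at every vertex $z$,
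$$\text{generator degrees of }N_z\ \le\ \tfrac12(n+1-\ell(z))\ \le\ \text{generator degrees of }N_z^!.\tag{13}$$
A summand $B(z)\langle j\rangle$ contributes a generator of degree $j$ to both modules, so $\ell(z)+2j=n+1$. By (U), $N$ is standard on every upper subinterval of length $\le d$. Its top summand is $(B(sw),b^{sw})$, since $b^\theta_{sw}(1,1)=1$.

Suppose now that $(x,sw)$ itself has length $\le d$. Let $\epsilon$ be the projector of $N$ onto $B(sw)$. As in Lemma 3.2, the maps $(\epsilon_y-\epsilon_{sy})/(y^{-1}\alpha_s)$ form an endomorphism of $N$, of degree $-1$. At a maximal vertex where it is nonzero, it would map the stalk into the costalk, contradicting (13). So $\epsilon_y=\epsilon_{sy}$. With $\beta=x^{-1}\alpha_s$, we may therefore identify
$$B(sw)_x=B(sw)_{sx},\qquad r_{x,sx}=\text{reduction mod }\beta,\qquad b^{sw}_x=\beta^{-1}b^{sw}_{sx}.\tag{14}$$

### Step 5. Deformation along an edge

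Let $x<sx$, and choose $\xi$ positive on $x^{-1}\Phi^+$ with $\xi(\beta)=1$. For a sheaf $L$ with pairing, let $H(L)$ be the specialization of its sections over $\{x,sx\}$. As a vector space, $H(L)=L_{x,\xi}\oplus L_{sx,\xi}$. By (5), its filtration has exact sequences
$$0\to F_{k-1}L_{sx,\xi}\to F_kH(L)\to F_kL_{x,\xi}\to0.\tag{15}$$
Give it the form $Q_\tau=b_x\oplus(-\tau b_{sx})$.

**Claim.** Let $(x,w)$ be spherical of length $d$, with $w<sw$. For $0<\tau\le1$, the space $(H(M),Q_\tau)$ is Lefschetz with defect $\delta(x,w)$.

*Proof.* If $sx\not\le w$, then $H(M)=M_{x,\xi}$ and there is nothing to prove. This also covers length zero. So assume $sx\le w$, and assume the claim for shorter pairs. Apply Step 2 to the second class in (12), for which $\eta_x-\eta_{sx}=-\beta$.

We first check that $H(C)$ is weakly polarized. It suffices to check $H(B(z))$ for $x<z<w$. If $z<sz$, this follows from the claim for $(x,z)$ and $\delta(x,z)=0$.

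If $sz<z$, use (14) and an orthogonal basis of primitive vectors of $B(z)_{sx,\xi}$. A basis vector $a$ of degree $i$ and square $(-1)^i$ contributes an orthogonal filtered summand spanned by $(a,a)$ in degree $i$ and $(0,a)$ in degree $i+1$. Its primitive spaces in these degrees are spanned by $(a,a)$ and $(\tau a,a)$. Their squares are $(-1)^i(1-\tau)$ and $(-1)^{i+1}\tau(1-\tau)$, as required.

We now show that $Q_\tau$ is nondegenerate on $F_kH(M)$. If $2k\ge d-1$, then $F_kH(M)=H(M)$ by the bound on $\deg h$ in Step 4, and nondegeneracy is clear.

Let $2k\le d-2$, and let $v=(a,a')$ lie in the radical of $F_kH(M)$. By (15), $a'$ is primitive of degree $k$. Since $v$ is isotropic, $b_x(a,a)=\tau b_{sx}(a',a')$. By adjunction, $fv$ is primitive of degree $k$ in $H(C)$. Therefore (F1) gives
$$0\le(-1)^kQ_\tau(fv,fv)=(-1)^k\xi(\eta_x-\eta_{sx})\,\tau b_{sx}(a',a')=-\tau(-1)^kb_{sx}(a',a').$$
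Since $M_{sx,\xi}$ is polarized, $a'=0$. Then (15) shows that $a$ lies in the radical of $F_kM_{x,\xi}$. So $a=0$ by Step 3.

The defect is thus constant for $0<\tau\le1$. For small $\tau$, (15) and a Schur complement give
$$\operatorname{signature}(Q_\tau|F_k)=\operatorname{signature}(b_x|F_k)-\operatorname{signature}(b_{sx}|F_{k-1}).$$
By (9), the defect is $\delta(x,w)+q\,\delta(sx,w)=\delta(x,w)$. ∎

### Step 6. The signs

We apply the induction principle to the property $\delta=0$.

In case (I), equation (14) gives $\delta(x,sw)=\delta(sx,sw)$, which is zero by induction.

In case (II), the sheaf $N=\theta B(w)$ is standard on $[sx,sw]$ by Step 4. Let $K_z$ be its multiplicity spaces.

For $z>sx$, the pair $(z_-,w)$ has length less than $d$, where $z_-=\min(z,sz)$. By (8) and Step 5 with $\tau=1$, a specialization of $N_z$ is polarized. So the form on its orthogonal summand $K_z$ is definite of sign $(-1)^{j_z}$. By induction, the summands indexed by $sx<z<sw$ therefore contribute no defect at $sx$.

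Now apply Step 5 to $(x,w)$ itself, with $\tau=1$. It gives
$$\delta(x,w)=\operatorname{defect}(N_{sx,\xi})=\delta(sx,sw)+\operatorname{defect}(K_{sx}).$$
The last term is concentrated in degree $d/2$, while both $\delta$'s have degree less than $d/2$. Hence $\delta(x,w)=\delta(sx,sw)$. This proves (II), and with it Theorem 5.1. ∎

## 7. Proofs of Theorems A and B

**Theorem B.** Theorem 5.1 gives the sheaf interpretation, the Hodge theory and nonnegativity. Let $M=B(w)$.

Its costalks below $w$ live in positive degrees, so a degree zero section is determined by its value at $w$. Hence $P_{x,w}(0)\le1$. For an edge $x\to y$, Lemma 3.1 gives a graded surjection $M_x/\mathfrak mM_x\to M_y/\mathfrak mM_y$. Following directed paths, we obtain
$$P_{x,w}-P_{y,w}\in\mathbb N[q]\qquad(x\le y\le w).$$
Taking $y=w$ gives $P_{x,w}(0)=1$.

It remains to prove the edge criterion, which extends that of Carrell and Peterson. Write $P_{y,w}=\sum p_iq^i$ and $m=\ell(w)-\ell(y)$. Localizing at each label shows that the determinant of $M_y^!\to M_y$ is, up to a scalar, $\prod_{y\to z}\beta_{yz}^{P_{z,w}(1)}$, where $\beta_{yz}$ is the label. Comparing degrees gives
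$$\sum_{y\to z\le w}P_{z,w}(1)=\sum_i(m-2i)p_i.$$
Suppose $y<w$ and $P_{z,w}=1$ for all $z\in(y,w]$. Then the number of outgoing edges at $y$ is $m+\sum_{i>0}(m-2i)p_i$. By nonnegativity and the degree bound, this equals $m$ exactly when $P_{y,w}=1$. Descending induction and monotonicity now give the criterion.

The order $\le_{T\setminus A}$ is opposite to $\le_A$, and the definition of spherical pairs is invariant under reversal. So the same results apply to $P_{T\setminus A}(w,x)$. ∎

**Theorem A.** For $A=\hat T\setminus W$, every pair $x\le_Ay$ in $\hat W$ is spherical [CD, §4]. The map $\varphi$ identifies each interval of $V$, with its graph and differences of dimension, with an interval of $\le_A$ [CD, 2.3 and 5.2]. Apply Theorem B and (1). ∎
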